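\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\operatorname{\bf E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-6pt}{-5pt}{\normalsize\bf}}
\makeatother

\title{Nonlocal Games with Noisy States : Decidable and Undecidable}
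\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the players of a nonlocal game share an unlimited number of copies of a fixed
state $\psi$. Their best winning probability cannot be approximated by any algorithm when $\psi$ is
an EPR pair. Qin and Yao showed that it can be when $\psi$ is noisy and has maximally mixed marginals.
We settle the problem for every finite-dimensional $\psi$: it is undecidable exactly when
the players can obtain a perfectly correlated bit by a measurement that disturbs $\psi$.
For all other states, including all states of full rank and the amplitude-damped EPR pair,
a number of copies linear in the number of questions suffices, and for a fixed
accuracy and number of answers the problem is in NP. The proof rests on an inequality for one copy
of the state, which we tensorize by induction on the number of copies.
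\end{abstract}

\section{Introduction}

The theorem $\mathrm{MIP}^*=\mathrm{RE}$~\cite{JNVWY} says that the entangled value of a nonlocal game cannot
be computed, even approximately. The strategies behind it use an unbounded number of perfect EPR
pairs. Qin and Yao~\cite{QY21} discovered that a constant amount of depolarizing noise on each pair makes the value
computable. Their proof uses an invariance principle to replace most of the qubits by Gaussian
variables, and it requires the marginals of the noisy state to be maximally mixed.

That requirement excludes almost every state, and in particular the states produced by non-unital noise such
as amplitude damping. In this paper we remove it, and we also treat the states
whose maximal correlation is $1$. The outcome is a complete classification. One of its consequences
is that noise does not always help the algorithm: for dephased EPR pairs the problem remains undecidable.

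\subsection{Games with a fixed shared state}
A game $\G$ with $s$ questions and $t\ge2$ answers consists of a distribution $\pi$ on $[s]^2$
and a predicate $V(a,b|x,y)\in\{0,1\}$, where $x,y\in[s]$ and $a,b\in[t]$.
Throughout, $\psi$ is a density matrix on a finite-dimensional space $A\otimes B$, with marginals $\alpha$ and
$\beta$. By restricting to their supports we assume that $\alpha$ and $\beta$ are invertible.

\begin{definition}
The value of $\G$ with $n$ copies of $\psi$ is
\[
\omega_n(\G,\psi)=\max_{P,Q}\ \E_{(x,y)\sim\pi}\sum_{a,b}V(a,b|x,y)\,\tr\big[\psi^{\otimes n}(P^x_a\otimes Q^y_b)\big],
\]
where each $(P^x_a)_a$ is a POVM on $A^{\otimes n}$ and each $(Q^y_b)_b$ is a POVM on $B^{\otimes n}$.
We put $\omega(\G,\psi)=\sup_n\omega_n(\G,\psi)$ and $\omega^*(\G)=\sup_\psi\omega(\G,\psi)$.
\end{definition}

\begin{theorem}[Qin and Yao~\cite{QY21}]\label{thm:QY}
Suppose that $\alpha$ and $\beta$ are maximally mixed and that the quantum maximal correlation of $\psi$
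is less than $1$. Then there is a computable $N=N(s,t,\eps)$ such that $\omega_N(\G,\psi)\ge\omega(\G,\psi)-\eps$
for every game with $s$ questions and $t$ answers.
\end{theorem}

This is a quantum counterpart of the decidability of non-interactive simulation, proved by Ghazi, Kamath and
Sudan~\cite{GKS} for binary outputs and by De, Mossel and Neeman~\cite{DMN18} in general; see also~\cite{GKR}.
It was extended to quantum questions and answers in~\cite{QY23} and made efficient
in~\cite{DFNQXY}. Both extensions keep the hypothesis on $\psi$, and we know of no work that removes it.

The hypothesis matters for the method. If $X$ and $Y$ are centered observables on $A$, then the
commutator of their normalized sums over $n$ copies concentrates around $\tr(\alpha[X,Y])$. This vanishes
for all $X,Y$ only if $\alpha$ is maximally mixed. For any other $\alpha$, the limiting variables do not commute,
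so they cannot be replaced by ordinary Gaussians.

\paragraph{Question:} For which states $\psi$ can $\omega(\G,\psi)$ be approximated by an algorithm?

\paragraph{Main Result:} Exactly for the states that have no coherent common bit.

\begin{definition}
A \emph{common bit} of $\psi$ is a pair of orthogonal projections $\Pi$ on $A$ and $\Pi'$ on $B$ such that
$(\Pi\otimes I)\psi=(I\otimes\Pi')\psi$. It is \emph{trivial} if $\Pi\in\{0,I\}$. It is \emph{coherent} if $\Pi\otimes I$
does not commute with $\psi$.
\end{definition}

In words, a common bit is a pair of local measurements whose outcomes always agree, and it is coherent
if performing them changes the state.

\begin{theorem}\label{thm:main}
Let $\psi$ be any finite-dimensional bipartite state.
\begin{enumerate}
\item[(a)] If $\psi$ has no coherent common bit, there is $C=C(\psi)$ such that for all $\eps\in(0,1]$ and all
games with $s$ questions and $t$ answers,
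\[
\omega_N(\G,\psi)\ge\omega(\G,\psi)-\eps\qquad\text{whenever}\qquad N\ge s\cdot\exp\exp\exp\big((t/\eps)^C\big).
\]
Hence, if $\psi$ has algebraic entries, there is an algorithm which, given $\G$ and $\eps$, computes
$\omega(\G,\psi)$ to within $\eps$.
\item[(b)] If $\psi$ has a coherent common bit, there is $c=c(\psi)>0$ such that for every $\theta\in(0,c)$ it is undecidable
to distinguish games with $\omega(\G,\psi)\ge c$ from games with $\omega(\G,\psi)\le\theta$.
\end{enumerate}
\end{theorem}

Part (a) covers every state of full rank, since for such a state $\Pi\otimes I=I\otimes\Pi'$ and the bit is trivial.
It also covers the amplitude-damped EPR pair, whose support is spanned by $\ket{10}$ and
$\ket{00}+\sqrt{1-p}\,\ket{11}$ for some $p\in(0,1)$. The first vector forces a common bit to be diagonal, and the two
vectors together force it to be trivial. Part (b) covers an EPR pair that suffers a phase flip
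with any probability other than $1/2$.

Our approach to (a) is modeled on the discrete proof of Majority is Stablest by De, Mossel and Neeman~\cite{DMN13}.
They avoided Gaussian space by finding an inequality for a single coordinate in a form that survives induction on the dimension.
For the sum-of-squares version of their proof they then passed to polynomial approximations
whose degree does not depend on the dimension. We do both things for matrices. Our inequality, Theorem~\ref{thm:tensor},
says that the joint moments of noisy observables remain bounded when the noise rates are made slightly complex.
It takes the place of hypercontractivity, and it lets us replace a strategy by a low-degree one with almost the
same moments. The constraint that a measurement be positive is then expressed through a polynomial,
and a direct count shows that moments of low-degree polynomials are nearly preserved when the copies are hashed into a few buckets.

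Several of the tools are borrowed. The forms on which we induct are those of Christensen and Sinclair~\cite{CS}.
Obtaining low-degree approximations from analyticity in a thin domain is an idea found in Mendel and Naor~\cite{MN}
and in Barvinok~\cite{Barvinok}. The hashing is that of CountSketch~\cite{CCF}, and plays the role of the random
projection in~\cite{GKR}. The overall order of the steps (smooth, set aside the influential copies, reduce, round)
is that of~\cite{GKS,QY21}.

\subsection{Multi-prover proofs with noise}
Dong, Fu, Natarajan, Qin, Xu and Yao~\cite{DFNQXY} proved that, for the states of Theorem~\ref{thm:QY},
two-prover proof systems with answers of constant length recognize only languages in NEXP. Their certificate is
a low-degree strategy that passes a test of approximate positivity. Our proof produces a certificate of the same kind
for every state on the decidable side.

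\begin{theorem}\label{thm:NP}
Fix $t$, $\eps>0$ and a state $\psi$ with algebraic entries and no coherent common bit. Given a game $\G$ with $t$ answers
and a rational $v$, the problem of distinguishing $\omega(\G,\psi)\ge v+\eps$ from $\omega(\G,\psi)\le v$ is in NP.
\end{theorem}

Applying this to games of exponential size, we see that provers who share copies of such a state, and give answers of constant
length, can prove only languages in NEXP with a constant gap. We note that our dependence on $t$ and $\eps$
is triply exponential and that we have not tried to optimize it.

\section{Maximal correlation}

In this section we set up the Fourier expansion that we use and reduce part (a) to states whose correlation is less than $1$.
We write $\M$ for the algebra of matrices on $A$. We treat states as functionals and omit tensor powers, so that
$\alpha(X)=\tr(\alpha^{\otimes n}X)$ for $X\in\M^{\otimes n}$, and likewise for $\beta$ and $\psi$. On $\M$ we use the inner product
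\[
\langle X,X'\rangle_\alpha=\tr\big(\alpha^{1/2}X^\dagger\alpha^{1/2}X'\big),
\]
which is real on Hermitian matrices and satisfies $\langle I,X\rangle_\alpha=\alpha(X)$. Besides its norm $\|X\|_\alpha$ we need the
operator norm $\|X\|$ and the norm $\|X\|_2=\alpha(X^\dagger X)^{1/2}$. The same notation applies to $B$ and to tensor powers.
For Hermitian $X$ and $Y$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:norms}
\|X\|_\alpha\le\|X\|_2\le\|X\|,\qquad |\psi(X\otimes Y)|\le\|X\|_2\|Y\|_2 .
\end{equation}

\begin{definition}
The \emph{correlation} $\rho(\psi)$ is the maximum of $\psi(X\otimes Y)$ over Hermitian $X,Y$ with
$\alpha(X)=\beta(Y)=0$ and $\|X\|_\alpha,\|Y\|_\beta\le1$.
\end{definition}

This is a symmetric variant of Beigi's quantum maximal correlation~\cite{Beigi}, and the two agree for maximally mixed marginals.
Variants of this type are studied by George and Tomamichel~\cite{GT}.

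By the singular value decomposition there are orthonormal bases of Hermitian matrices $e_0=I,e_1,\dots$ on $A$ and
$e'_0=I,e'_1,\dots$ on $B$ such that $\psi(e_\sigma\otimes e'_{\sigma'})$ is $\rho_\sigma$ if $\sigma=\sigma'$ and zero otherwise. Here $\rho_0=1$ and
$0\le\rho_\sigma\le\rho(\psi)$ for $\sigma\ne0$. Let $r\ge1$ bound the total number of basis elements other than the two identities,
and let $\kappa\ge1$ bound their operator norms.

For a string $\sigma=(\sigma_1,\dots,\sigma_n)$ put $e_\sigma=\bigotimes_ie_{\sigma_i}$ and $\rho_\sigma=\prod_i\rho_{\sigma_i}$, and let $|\sigma|$ be the number of its
nonzero entries. Every $X\in\M^{\otimes n}$ has an expansion $X=\sum_\sigma\wh X(\sigma)e_\sigma$. Its \emph{degree} is the largest
$|\sigma|$ that occurs. For Hermitian $X$ and $Y$ the coefficients are real, and
\begin{equation}\label{eq:parseval}
\sum_\sigma\wh X(\sigma)^2=\|X\|_\alpha^2,\qquad
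\psi(X\otimes Y)=\sum_\sigma\rho_\sigma\wh X(\sigma)\wh Y(\sigma),\qquad 0\le\rho_\sigma\le\rho(\psi)^{|\sigma|},
\end{equation}
where the second sum runs over the strings that index both bases. For $z\in\C$ the noise operator is defined by
$T_ze_\sigma=z^{|\sigma|}e_\sigma$. On one copy, $T_zX=zX+(1-z)\alpha(X)I$. For $z\in[0,1]$ the map $T_z$ is unital and completely positive, so it takes POVMs to POVMs.

The next two claims are proved in Appendix~\ref{app:rho}.

\begin{claim}\label{clm:rho}
If every common bit of $\psi$ is trivial, then $\rho(\psi)<1$.
\end{claim}

\begin{claim}\label{clm:reduce}
If $\psi$ has no coherent common bit, there are a state $\psi_*$ with $\rho(\psi_*)<1$ and a constant $C$ such that
\[
\omega_n(\G,\psi)\le\omega_n(\G,\psi_*)\le\omega_{\lceil Cn/\eps\rceil}(\G,\psi)+\eps
\]
for all $\G$, $n$ and $\eps>0$. In particular $\omega(\G,\psi)=\omega(\G,\psi_*)$. If $\psi$ has algebraic entries, then $\psi_*$ can be chosen to have them too.
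\end{claim}

\section{Our tensorization theorem}

The following inequality is the source of all our dimension-free estimates. For real noise rates it is obvious.
The point is that it holds in a complex neighborhood whose width does not depend on $n$.

\begin{theorem}\label{thm:tensor}
Let $L\ge2$ and $0<\delta<1$, and set
\[
\eta=\frac1L\Big(\frac{\delta}{(r+1)\kappa^3}\Big)^L,\qquad \D=\{z\in\C:\operatorname{dist}(z,[0,1-\delta])\le\eta\}.
\]
Then for all $n$, all $X_1,\dots,X_L\in\M^{\otimes n}$ and all $z_1,\dots,z_L\in\D$,
\[
\big|\alpha(T_{z_1}X_1\cdot T_{z_2}X_2\cdots T_{z_L}X_L)\big|\le\|X_1\|\cdots\|X_L\|.
\]
\end{theorem}

Bounds in terms of operator norms need not tensorize, so we induct on a stronger property.

\begin{definition}
An $L$-linear form $\Lambda$ on a matrix algebra is \emph{factorizable} if
\[
\Lambda(X_1,\dots,X_L)=V_0\,\pi_1(X_1)\,V_1\,\pi_2(X_2)\cdots\pi_L(X_L)\,V_L ,
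\]
where $\pi_j$ is a $*$-representation on a finite-dimensional Hilbert space $\HH_j$, each $V_j:\HH_{j+1}\to\HH_j$ is a contraction,
and $\HH_0=\HH_{L+1}=\C$.
\end{definition}

A factorizable form is bounded by $\prod_j\|X_j\|$. A convex combination of factorizable forms is factorizable:
take the direct sums of the representations and of $V_1,\dots,V_{L-1}$, and join the different $V_0$ into a row and the different $V_L$ into a column,
each multiplied by the square root of its weight.

\subsection{The base case}
Let $\Lambda_z(X_1,\dots,X_L)=\alpha(T_{z_1}X_1\cdots T_{z_L}X_L)$ be the form on one copy. Thus $\Lambda_0=\prod_j\alpha(X_j)$.
For a string $\sigma$ of length $L$ let $\Gamma_\sigma(X_1,\dots,X_L)=\prod_j\wh{X_j}(\sigma_j)$.
We first show that $\Lambda_0$ can be perturbed in every relevant complex direction.

\begin{claim}\label{clm:perturb}
If $|\sigma|\ge2$ and $\zeta\in\C$ satisfies $|\zeta|\le\kappa^{-2L}$, then $\Lambda_0+\zeta\Gamma_\sigma$ is factorizable.
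\end{claim}

\begin{proof}
Let $\HH$ be $\M$ with the Hilbert--Schmidt inner product, on which $\M$ acts by left multiplication. Put $\Omega=\alpha^{1/2}$ and
$f_i=\alpha^{1/2}e_i$. Then $\Omega=f_0$ is a unit vector, $f_i$ has norm at most $\kappa$, $f_i\perp\Omega$ for $i\ne0$, and
\[
\langle\Omega,Xf_i\rangle=\langle f_i,X\Omega\rangle=\wh X(i).
\]
Let $p<p'$ be the first and last positions where $\sigma$ is nonzero. For $j\le p$ and for $j\ge p'$ take $\HH_j=\HH$ and $\Omega_j=\Omega$, and put
$u_p=f_{\sigma_p}$ and $v_{p'}=f_{\sigma_{p'}}$. For $p<j<p'$ take $\HH_j=\HH\oplus\HH$ with the diagonal action, and put
\[
\Omega_j=(\Omega,0),\qquad v_j=(0,\Omega),\qquad u_j=(0,f_{\sigma_j}).
\]
Write $\zeta=\zeta_p\cdots\zeta_{p'-1}$ with $|\zeta_j|\le\kappa^{-2}$. Let $V_0=\bra{\Omega}$ and $V_L=\ket{\Omega}$, and for $1\le j<L$ let
\[
V_j=\begin{cases}\ket{\Omega_j}\bra{\Omega_{j+1}}+\zeta_j\ket{u_j}\bra{v_{j+1}}&\text{if }p\le j<p',\\
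\ket{\Omega_j}\bra{\Omega_{j+1}}&\text{otherwise.}\end{cases}
\]
These are contractions because $u_j\perp\Omega_j$ and $v_{j+1}\perp\Omega_{j+1}$. Now expand the product. For $p<j<p'$ the matrix $X_j$ preserves the two
summands of $\HH_j$, so a nonzero term uses either the first part of every $V_j$, or the second part of every $V_j$ with $p\le j<p'$.
These two terms are $\Lambda_0$ and $\zeta\Gamma_\sigma$.
\end{proof}

\begin{claim}\label{clm:base}
For every $z\in\D^L$ the form $\Lambda_z$ is factorizable.
\end{claim}

\begin{proof}
Choose $w\in[0,1-\delta]^L$ with $|z_j-w_j|\le\eta$. Since $\eta\le\delta$, we have $|z_j|\le1$. The form $\Lambda_w$ is a convex combination of the forms
\[
\alpha\Big(\prod_{j\in J}X_j\Big)\prod_{j\notin J}\alpha(X_j),\qquad J\subseteq[L],
\]
with weights $\prod_{j\in J}w_j\prod_{j\notin J}(1-w_j)$. Each of these is factorizable: use the vector $\Omega^{\otimes(L+1)}$ in $\HH^{\otimes(L+1)}$, and let $X_j$
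act on the last factor if $j\in J$ and on the $j$th factor if not. The weight of $J=\emptyset$ is at least $\delta^L$. Hence
$\Lambda_w=\delta^L\Lambda_0+(1-\delta^L)\Lambda'$ with $\Lambda'$ factorizable, and it suffices to treat the form $\Lambda_0+\delta^{-L}(\Lambda_z-\Lambda_w)$.

Expanding each $X_j$ in the basis gives
\[
\Lambda_z-\Lambda_w=\sum_\sigma c_\sigma\Gamma_\sigma,\qquad
c_\sigma=\Big(\prod_{j:\sigma_j\ne0}z_j-\prod_{j:\sigma_j\ne0}w_j\Big)\,\alpha(e_{\sigma_1}\cdots e_{\sigma_L}).
\]
Here $c_\sigma=0$ if $|\sigma|\le1$, and $|c_\sigma|\le L\eta\kappa^L$ always. Let $n_0\le(r+1)^L$ be the number of strings. Our form is the average over $\sigma$
of $\Lambda_0+n_0\delta^{-L}c_\sigma\Gamma_\sigma$. By the choice of $\eta$ we have $n_0\delta^{-L}|c_\sigma|\le\kappa^{-2L}$, so Claim~\ref{clm:perturb} completes the proof.
\end{proof}

\subsection{The inductive step}
It remains to add the copies one at a time.

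\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
Let $\Lambda_z^{(n)}$ be the form in the theorem. We show by induction that it is factorizable, the case $n=1$ being Claim~\ref{clm:base}.
Suppose that $\Lambda_z^{(n-1)}$ is given by $(\pi_j,V_j)$ and $\Lambda_z$ by $(\pi'_j,V'_j)$. The representations $\pi_j\otimes\pi'_j$ and the contractions $V_j\otimes V'_j$
define a factorizable form on $\M^{\otimes n}$. On arguments $X_j\otimes X'_j$ it equals
$\Lambda_z^{(n-1)}(X_1,\dots,X_L)\,\Lambda_z(X'_1,\dots,X'_L)$, as does $\Lambda_z^{(n)}$. By multilinearity the two forms are equal.
\end{proof}

\section{Bounding the number of copies}\label{sec:copies}

In this section we prove part (a) of Theorem~\ref{thm:main}. By Claim~\ref{clm:reduce} we may assume that $\rho=\rho(\psi)<1$.
Fix $\eps\in(0,1]$ and a game $\G$, and set
\begin{equation}\label{eq:params}
K=\frac{24t^6}{\eps},\quad k=\Big\lceil\frac{5t^4}{\eps}\Big\rceil,\quad L=2k+2,\quad \delta=\frac{\eps(1-\rho)}{2t^2},\quad
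W=t^2+Kt^29^k,\quad\gamma=\frac{\eps}{2W}.
\end{equation}

\subsection{Replacing positivity by a polynomial}
A \emph{formal strategy} on $n$ copies is a family of Hermitian matrices $F^x_a$ on $A^{\otimes n}$ and $G^y_b$ on $B^{\otimes n}$ with
$\sum_aF^x_a=I$ and $\sum_bG^y_b=I$. The matrices need not be positive. We measure how far they are from positive with the polynomial
\[
q(u)=\frac{(2u-1)^{2k}}{4k^2}.
\]
Since $y^k\ge k(y-1)$ for $y\ge1$, we have $q(u)\ge\operatorname{dist}(u,[0,1])^2$ for all real $u$. On $[0,1]$ we have $q\le1/(4k^2)$.
Define the \emph{defect}
\[
\Def(F^x)=\sum_{b}\alpha\big(q(F^x_b)\big)+\sum_{a,b}\alpha\big(F^x_a\,q(F^x_b)\,F^x_a\big)\ge0,
\]
and define $\Def(G^y)$ in the same way with $\beta$. A POVM $P$ satisfies $\sum_aP_a^2\preceq I$, so its defect is at most $t/(2k^2)$.
The \emph{score} of a formal strategy is
\[
\score(F,G)=\E_{(x,y)\sim\pi}\Big[\sum_{a,b}V(a,b|x,y)\,\psi(F^x_a\otimes G^y_b)-K\,\Def(F^x)-K\,\Def(G^y)\Big].
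\]
By a \emph{moment} we mean the value of $\psi$ on a product of at most $L$ of the matrices $F^x_a\otimes I$ and $I\otimes G^y_b$.
The absolute values of the coefficients of $q$ sum to $9^k/(4k^2)$. So a defect is a linear combination of moments whose coefficients
have absolute sum at most $t^29^k/2$, and the score is such a combination with absolute sum at most $W$.

\begin{claim}\label{clm:round}
Every formal strategy on $N$ copies satisfies $\score(F,G)\le\omega_N(\G,\psi)+\eps$.
\end{claim}

The proof clips the eigenvalues to $[0,1]$ and renormalizes. It appears in Appendix~\ref{app:missing}.

\subsection{Smoothing the strategy}
We next turn a strategy into a formal strategy of bounded degree. Simply truncating the expansion of $T_{1-\delta}X$ is not enough,
because we need to control moments of order $L$. Instead we use the following multipliers, which are constructed in Appendix~\ref{app:poly}.
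Let $\eta$ and $\D$ be as in Theorem~\ref{thm:tensor}.

\begin{claim}\label{clm:multiplier}
Put $M=3/\eta$ and $d=\lceil3e^M(L(M+2)+\log(L/\gamma))\rceil$. There are numbers $\mu_j\in[0,1]$, with $\mu_0=1$ and $\mu_j=0$ for $j>d$,
such that every polynomial $\phi(z)=\sum c_{j_1,\dots,j_L}z_1^{j_1}\cdots z_L^{j_L}$ with $|\phi|\le1$ on $\D^L$ satisfies
\[
\Big|\sum c_{j_1,\dots,j_L}\,\mu_{j_1}\cdots\mu_{j_L}-\phi(1-\delta,\dots,1-\delta)\Big|\le\gamma .
\]
\end{claim}

Define $\wt Te_\sigma=\mu_{|\sigma|}e_\sigma$, and likewise on $B$.

\begin{claim}\label{clm:smooth}
Let $(P,Q)$ be a strategy on $n$ copies that wins with probability $v$. Then $F^x_a=\wt TP^x_a$ and $G^y_b=\wt TQ^y_b$ form a formal strategy of degree
at most $d$, with $\|F^x_a\|_\alpha,\|G^y_b\|_\beta\le1$ and $\score(F,G)\ge v-3\eps$.
\end{claim}

\begin{proof}
Everything except the bound on the score is immediate from $\mu_0=1$, $\mu_j\in[0,1]$ and~\eqref{eq:norms}.
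Taking $\phi=z_1^j$ in Claim~\ref{clm:multiplier} gives $1-\mu_j\le1-(1-\delta)^j+\gamma\le j\delta+\gamma$. Since $j\rho^j\le1/(1-\rho)$, it follows from~\eqref{eq:parseval} that
\[
\big|\psi(P^x_a\otimes Q^y_b)-\psi(F^x_a\otimes G^y_b)\big|\le\max_j\rho^j(1-\mu_j^2)\le\frac{2\delta}{1-\rho}+2\gamma=\frac{\eps}{t^2}+2\gamma .
\]
Now let each of $X_1,\dots,X_L$ be $I$ or one of the $P^x_a$. By Theorem~\ref{thm:tensor}, Claim~\ref{clm:multiplier} applies to
$\phi(z)=\alpha(T_{z_1}X_1\cdots T_{z_L}X_L)$, and it gives
\[
\big|\alpha(\wt TX_1\cdots\wt TX_L)-\alpha(T_{1-\delta}X_1\cdots T_{1-\delta}X_L)\big|\le\gamma .
\]
As $(T_{1-\delta}P^x_a)_a$ is a POVM, we conclude that $\Def(F^x)\le t/(2k^2)+\gamma t^29^k/2$. The same holds for $G^y$. Therefore
\[
\score(F,G)\ge v-\eps-2t^2\gamma-\frac{Kt}{k^2}-Kt^29^k\gamma\ge v-2\eps-2W\gamma=v-3\eps.\qedhere
\]
\end{proof}

\subsection{Hashing the copies}
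Call the matrices $e_i\otimes I$ and $I\otimes e'_i$ with $i\ne0$ the \emph{letters}. There are at most $r$ of them. They are Hermitian, have norm at most $\kappa$
and have mean zero under $\psi$. Each matrix of our formal strategy can be written as
\[
F=\sum_{S\subseteq[n],\,|S|\le d}\ \sum_{g}\wh F(S,g)\prod_{i\in S}g_i^{(i)},\qquad\sum_{S,g}\wh F(S,g)^2\le1,
\]
where $g=(g_i)_{i\in S}$ is a tuple of letters and $g^{(i)}$ denotes the letter $g$ acting on copy $i$. Put $\Inf_i(F)=\sum_{S\ni i}\sum_g\wh F(S,g)^2$, so that
$\sum_i\Inf_i(F)\le d$.

Fix $\tau>0$ and an integer $m$. Call $i$ \emph{heavy} if $\Inf_i(F)>\tau$ for one of the $2st$ matrices of the formal strategy, and \emph{light} otherwise.
The set $H$ of heavy indices has size at most $2std/\tau$. Take $m$ new copies. For each light $i$ choose a new copy $h(i)$ and a sign $\xi_i$,
all uniformly and independently. Define a matrix on $|H|+m$ copies by
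\[
F^\sharp=\sum_{S:\ h\text{ is injective on }S\setminus H}\ \sum_g\wh F(S,g)\prod_{i\in S\cap H}g_i^{(i)}\prod_{i\in S\setminus H}\xi_i\,g_i^{(h(i))}.
\]
The same $h$ and $\xi$ are used for both players. The map $F\mapsto F^\sharp$ is linear and fixes $I$. It preserves Hermiticity and the player on whose side $F$ acts.
So $(F^\sharp,G^\sharp)$ is a formal strategy of degree at most $d$.

\begin{claim}\label{clm:hash}
If $F_1,\dots,F_\ell$ are matrices of the formal strategy and $\ell\le L$, then
\[
\big|\E\,\psi(F_1^\sharp\cdots F_\ell^\sharp)-\psi(F_1\cdots F_\ell)\big|\le2(d+1)^L(dLr\kappa)^{dL}\Big(\sqrt\tau+\frac{(dL)^2}{m}\Big).
\]
\end{claim}

The reason is that the terms which matter are those in which every light index occurs exactly twice, and such a term changes only if
two indices collide. The details are in Appendix~\ref{app:missing}.

\subsection{Collecting the error terms}
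We can now finish the argument.

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Choose $\tau$ and $m$, depending only on $\psi$, $t$ and $\eps$, so that the bound in Claim~\ref{clm:hash} is at most $\gamma$. Let $N=\lceil2std/\tau\rceil+m$.
Take any strategy, on any number of copies, and let $v$ be its winning probability. By Claims~\ref{clm:smooth} and~\ref{clm:hash},
\begin{equation}\label{eq:final}
\E\,\score(F^\sharp,G^\sharp)\ge v-3\eps-W\gamma\ge v-4\eps .
\end{equation}
Each $(F^\sharp,G^\sharp)$ uses at most $N$ copies, so Claim~\ref{clm:round} gives $\omega_N(\G,\psi)\ge v-5\eps$. Hence $\omega_N(\G,\psi)\ge\omega(\G,\psi)-5\eps$.

As for the size of $N$, the quantities $L$, $\log(1/\gamma)$ and $\log(1/\eta)$ are bounded by a polynomial in $t/\eps$. So $d$ is doubly exponential in such a polynomial,
and $m$ and $1/\tau$ can be taken triply exponential. Claim~\ref{clm:reduce} and a rescaling of $\eps$ give the stated bound for every state without a coherent common bit.
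Finally, $\omega_N$ is the maximum of a polynomial over a compact semialgebraic set, so it can be computed to any accuracy when $\psi$ has algebraic entries.
\end{proof}

\section{Short certificates}

The score is a polynomial in the coefficients of a formal strategy, and so it can be evaluated without writing down any large matrix.

\begin{proof}[Proof of Theorem~\ref{thm:NP}]
By Claim~\ref{clm:reduce} we may assume that $\rho(\psi)<1$. We may also take the bases $e_i,e'_i$ to have algebraic entries. We prove the theorem with gap $12\eps$, which suffices.
Since $\psi$, $t$ and $\eps$ are fixed, $d$ and $L$ are constants and $N=O(s)$.

The certificate is a formal strategy of degree at most $d$ on $N$ copies, given by rational coefficients. The last matrix for each question is not listed, since the
others determine it. There are $s^{O(1)}$ coefficients. Each moment expands into $s^{O(1)}$ terms, and each term is a product of at most $L$ coefficients and a bounded number of
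moments of letters on one copy. So the verifier can compute the score to within $\eps$ in polynomial time. It accepts if the result is at least $v+3\eps$.
If $\omega(\G,\psi)\le v$, it never accepts, by Claim~\ref{clm:round}.

Suppose that $\omega(\G,\psi)\ge v+12\eps$, and apply Section~\ref{sec:copies} to a strategy that wins with probability at least $v+11\eps$.
Distinct pairs $(S,g)$ that contribute to the same coefficient of $F^\sharp$ have distinct sets $S\setminus H$, and so carry orthogonal products of signs.
Hence the squared coefficients of each $F^\sharp$ have expected sum at most $1$. Let $Z$ be the sum of the squared coefficients of all $2st$ matrices.
By~\eqref{eq:final}, some choice of $h$ and $\xi$ satisfies
\[
\score(F^\sharp,G^\sharp)-\frac{\eps Z}{2st}\ge v+6\eps .
\]
The score is at most $1+\eps$ by Claim~\ref{clm:round}, and we may assume $v\ge-1$, so $Z=O(s)$. Thus rounding the coefficients to $O(\log s)$ bits changes the score by at most $\eps$, and the verifier accepts the rounded certificate.
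\end{proof}

\section{Undecidability from a coherent common bit}

In this section we prove part (b) of Theorem~\ref{thm:main}. Write $\Phi_D=\frac1D\sum_{i,j=1}^D\ket{ii}\bra{jj}$ for the maximally entangled state of dimension $D$.
The players cannot hope to remove the noise from their state. We show that they can nevertheless
prepare a state which contains $\Phi_D$ with a weight that does not depend on $D$.

\begin{claim}\label{clm:extract}
If $\psi$ has a coherent common bit, there is $c>0$ such that $\omega(\G,\psi)\ge c\cdot\omega_1(\G,\Phi_D)$ for all $\G$ and $D$.
\end{claim}

\begin{proof}
We describe a sequence of local operations, which can be absorbed into the players' POVMs.

\emph{Step 1: qubits.} Let $A_1,B_1$ be the ranges of $\Pi,\Pi'$ and let $A_0,B_0$ be their kernels. Then $\psi$ is supported on
$(A_0\otimes B_0)\oplus(A_1\otimes B_1)$. Since the bit is coherent, the off-diagonal block of $\psi$ is nonzero. So there are unit vectors $a_j\in A_j$ and $b_j\in B_j$ with
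$\zeta=\bra{a_0b_0}\psi\ket{a_1b_1}\ne0$. Complete $a_j$ to an orthonormal basis of $A_j$. Alice applies the channel whose Kraus operators are $\ket0\bra{a_0}+\ket1\bra{a_1}$
and $\ket j\bra a$, where $j\in\{0,1\}$ and $a$ runs over the other basis vectors of $A_j$. Bob does the same. The resulting state is
\[
p\ket{00}\bra{00}+(1-p)\ket{11}\bra{11}+\zeta\ket{00}\bra{11}+\bar\zeta\ket{11}\bra{00},
\]
where $0<p<1$ because $\zeta\neq0$.

\emph{Step 2: removing the bias.} As in von Neumann's procedure for a biased coin, each player takes two of these qubits and measures their parity. The outcomes agree, and
they are odd with probability $2p(1-p)$. In that case the players rename $01$ and $10$ as $0$ and $1$, and they hold
\[
\chi=\frac12\sum_{u,u'\in\{0,1\}}\lambda^{|u-u'|}\ket{uu}\bra{u'u'},\qquad\lambda=\frac{|\zeta|^2}{p(1-p)}\in(0,1].
\]
Both players know which attempts succeed. So from enough copies of $\psi$ they obtain any prescribed number $M$ of copies of $\chi$, with probability as close to $1$ as we like.

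\emph{Step 3: the Hamming code.} Take $M=2^j-1$. We have
\[
\chi^{\otimes M}=2^{-M}\sum_{u,u'\in\{0,1\}^M}\lambda^{\operatorname{dist}(u,u')}\ket{uu}\bra{u'u'},
\]
where $\operatorname{dist}$ is the Hamming distance. The Hamming code is perfect, so $\{0,1\}^M$ is partitioned into the code itself and the spheres of radius $1$ around the codewords.
Each player measures which part contains $u$. Again the outcomes agree, and with probability $M/(M+1)$ the outcome is a sphere. A sphere has $M$ points, any two of them at distance $2$.
After numbering these points, the players hold
\[
\lambda^2\,\Phi_M+(1-\lambda^2)\,\frac1M\sum_{i=1}^M\ket{ii}\bra{ii}\ \succeq\ \lambda^2\,\Phi_M .
\]

\emph{Step 4: playing the game.} The players divide $[M]$ into blocks of size $D$ and a remainder, and measure the block. On $\Phi_M$ this produces $\Phi_D$ with probability at least $1-D/M$.
They then use an optimal strategy for $\Phi_D$. The winning probability is a positive linear function of the state, so letting $M\to\infty$ proves the claim with $c=\lambda^2$.
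\end{proof}

We combine this with two known results.

\begin{theorem}[Ji, Natarajan, Vidick, Wright and Yuen~\cite{JNVWY}]\label{thm:RE}
There is an algorithm that maps a Turing machine to a game $\G$ such that $\omega_1(\G,\Phi_D)=1$ for some $D$ if the machine halts, and $\omega^*(\G)\le1/2$ if it does not.
\end{theorem}

In~\cite{JNVWY} the perfect strategy in the halting case is projective and consistent. The measurements of such a strategy commute with the marginals of its state.
Restricting to an eigenspace of the marginals therefore gives a perfect strategy on a maximally entangled state, which is the form stated here.

\begin{theorem}[Yuen~\cite{Yuen}]\label{thm:rep}
There is an absolute constant $C$ such that if $\G$ has $t$ answers and $\omega^*(\G)\le1/2$, then for $j\ge2$ its $j$-fold parallel repetition satisfies
$\omega^*(\G^{j})\le Cj^{-1/4}\log j\,\log t$.
\end{theorem}

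\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $c$ be as in Claim~\ref{clm:extract} and fix $\theta\in(0,c)$. Given a Turing machine, compute the game $\G$ of Theorem~\ref{thm:RE} and a $j$ for which the bound of
Theorem~\ref{thm:rep} is at most $\theta$. If the machine does not halt, then $\omega(\G^j,\psi)\le\omega^*(\G^j)\le\theta$. If it halts, then $\G^j$ has a perfect strategy on $\Phi_{D^j}$, and
Claim~\ref{clm:extract} gives $\omega(\G^j,\psi)\ge c$.
\end{proof}

\appendix

\section{Facts regarding $\rho(\psi)$}\label{app:rho}

The first proof is a finite-dimensional form of the standard analysis of the fixed points of a symmetric Markov map; compare~\cite{AC}.

\begin{proof}[Proof of Claim~\ref{clm:rho}]
Define
\[
U(Y)=\alpha^{-1/2}\tr_B[\psi(I\otimes Y)]\,\alpha^{-1/2},\qquad U'(X)=\beta^{-1/2}\tr_A[\psi(X\otimes I)]\,\beta^{-1/2}.
\]
For Hermitian $X$ and $Y$ we have $\psi(X\otimes Y)=\langle X,U(Y)\rangle_\alpha=\langle U'(X),Y\rangle_\beta$. Each of $U$ and $U'$ is unital, and is a completely positive map composed with a
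transposition. So $\Theta=UU'$ is unital and completely positive. It is self-adjoint for $\langle\cdot,\cdot\rangle_\alpha$, and hence $\alpha\circ\Theta=\alpha$. The number $\rho(\psi)^2$ is its largest
eigenvalue on the orthogonal complement of $I$. Since $\Theta$ does not increase the operator norm, $\rho(\psi)\le1$.

Suppose that $\rho(\psi)=1$. Then the space $\NN$ of fixed points of $\Theta$ contains a non-scalar matrix. For $X\in\NN$, the Schwarz inequality gives $\Theta(X^\dagger X)\succeq X^\dagger X$.
The two sides have the same mean under the invertible state $\alpha$, so they are equal. The same is true of $XX^\dagger$. Choi's theorem on the multiplicative domain~\cite{Choi} says that
these two equalities imply $\Theta(XZ)=\Theta(X)\Theta(Z)$ for all $Z$. Thus $\NN$ is a $*$-algebra, and left multiplication by $X\in\NN$ commutes with $\Theta$.

The adjoint of this multiplication is left multiplication by $\alpha^{-1/2}X^\dagger\alpha^{1/2}$, and it commutes with $\Theta$ too. Evaluating at $I$ shows that
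$\alpha^{-1/2}X^\dagger\alpha^{1/2}\in\NN$. So $\NN$ is invariant under the map $X\mapsto\alpha^{-1/2}X\alpha^{1/2}$. This map is diagonalizable with positive eigenvalues, so its logarithm is a polynomial in it.
Hence $[\log\alpha,X]\in\NN$ for all $X\in\NN$.

Let $R$ be the Hilbert--Schmidt projection of $\log\alpha$ onto $\NN$. This projection preserves Hermiticity and commutes with left and right multiplication by elements of $\NN$. So
$[R,X]=[\log\alpha,X]$ for $X\in\NN$. Choose a projection $\Pi\in\NN\setminus\{0,I\}$ that commutes with $R$: a spectral projection of $R$ if $R$ is not scalar, and any nontrivial projection in $\NN$ otherwise.
Then $\Pi$ commutes with $\alpha$.

Put $\Pi'=U'(\Pi)$, so that $0\preceq\Pi'\preceq I$ and $U(\Pi')=\Pi$. Then
\[
\psi\big((I-\Pi)\otimes\Pi'\big)=\langle I-\Pi,\Pi\rangle_\alpha=0,\qquad\psi\big(\Pi\otimes(I-\Pi')\big)=\langle\Pi,I-\Pi\rangle_\alpha=0 .
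\]
Both tensor products are positive semidefinite, so both annihilate $\psi$. It follows that $(\Pi\otimes I)\psi=(\Pi\otimes\Pi')\psi=(I\otimes\Pi')\psi$.
This implies $(I\otimes\Pi'^2)\psi=(I\otimes\Pi')\psi$, and as $\beta$ is invertible, $\Pi'$ is a projection. So $(\Pi,\Pi')$ is a nontrivial common bit.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:reduce}]
If $\psi$ has a nontrivial common bit, then by hypothesis the bit commutes with $\psi$. So $\psi$ is a mixture of two states whose supports are orthogonal on both $A$ and $B$.
A common bit of either state, extended by zero, is a common bit of $\psi$, and therefore it is not coherent. By induction on the dimension,
$\psi=\sum_jp_j\psi_j$ with $p_j>0$, where the $\psi_j$ have mutually orthogonal supports on both sides and have only trivial common bits.
The existence of a nontrivial common bit is a first-order statement over the reals. So if $\psi$ has algebraic entries, all the projections can be chosen algebraic.

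Let $\psi_*=\bigotimes_j\psi_j$. Tensor products of the bases that diagonalize the correlations of the $\psi_j$ diagonalize the correlation of $\psi_*$.
Hence $\rho(\psi_*)=\max_j\rho(\psi_j)$, which is less than $1$ by Claim~\ref{clm:rho}.

The state $\psi^{\otimes n}$ is a mixture of states $\psi_{j_1}\otimes\cdots\otimes\psi_{j_n}$, each of which can be obtained from $\psi_*^{\otimes n}$ by discarding subsystems.
This gives the first inequality. For the second, both players measure the label $j$ on each copy of $\psi$. The expected number of copies needed for every label to appear $n$ times is at most $Cn$,
where $C=\sum_j1/p_j$. By Markov's inequality, $\lceil Cn/\eps\rceil$ copies yield $\psi_*^{\otimes n}$ with probability at least $1-\eps$.
\end{proof}

\section{Approximation by polynomials}\label{app:poly}

\begin{proof}[Proof of Claim~\ref{clm:multiplier}]
Let $\vartheta=1-e^{-M}$ and $R=1+e^{-M}/2$, and define
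\[
g(w)=-\frac{1-\delta}{M}\log(1-\vartheta w).
\]
The Taylor coefficients of $g$ are nonnegative, $g(0)=0$ and $g(1)=1-\delta$. If $|w|\le R$ then $|\vartheta w|\le1-e^{-M}/2$. So $1-\vartheta w$ has positive real part and its modulus lies in $[e^{-M}/2,2]$.
Therefore $g(w)$ is within $(\log2+\pi/2)/M<\eta$ of the interval $[0,1-\delta]$, that is, $g(w)\in\D$.

Let $\mu_j$ be the sum of the Taylor coefficients of $g^j$ of order at most $d$. Then $0\le\mu_j\le g(1)^j\le1$, $\mu_0=1$, and $\mu_j=0$ for $j>d$.
The function $\phi(g(w_1),\dots,g(w_L))$ is holomorphic and bounded by $1$ on the closed polydisc of radius $R$. By Cauchy's estimate, its coefficient of $w_1^{i_1}\cdots w_L^{i_L}$ is at most
$R^{-i_1-\dots-i_L}$ in absolute value. The sum of all the coefficients is $\phi(1-\delta,\dots,1-\delta)$. The sum of those with every $i_l\le d$ is $\sum c_{j_1,\dots,j_L}\mu_{j_1}\cdots\mu_{j_L}$.
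The difference is therefore at most
\[
LR^{-d}(1-1/R)^{-L}\le L\exp\big(-de^{-M}/3\big)\,(3e^M)^L\le\gamma,
\]
where we used $\log R\ge1-1/R\ge e^{-M}/3$.
\end{proof}

\section{Missing proofs from Section~\ref{sec:copies}}\label{app:missing}

\begin{proof}[Proof of Claim~\ref{clm:round}]
Fix a question $x$, omit it from the notation, and put $D=\Def(F)^{1/2}$. Let $C_a$ be obtained from $F_a$ by moving each eigenvalue to the nearest point of $[0,1]$, and let $E_a=F_a-C_a$.
Then $E_b^2\preceq q(F_b)$, so for all $a$ and $b$,
\[
\|E_b\|_2\le D,\qquad\|E_bF_a\|_2\le D .
\]
Let $S=\sum_aC_a$, so that $I-S=\sum_bE_b$. Let $J=\max(S,1)^{-1/2}$, defined by functional calculus. Then $0\preceq J\preceq I$ and $(I-J)^2\preceq(I-S)^2$. Hence
$\|(I-J)Z\|_2\le\sum_b\|E_bZ\|_2$ for every matrix $Z$. We also have $\|Z'Z\|_2\le\|Z'\|\,\|Z\|_2$. From the identity
\[
JC_aJ-F_a=JC_a(J-I)-JE_a+(J-I)F_a
\]
we get $\|JC_aJ-F_a\|_2\le tD+D+tD\le3tD$. The matrices $JC_aJ$ are positive semidefinite and sum to $\min(S,1)$. The remainder $I-\min(S,1)=(I-S)_+$ is positive semidefinite, and its
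norm $\|\cdot\|_2$ is at most $\|I-S\|_2\le tD$. Adding it to the first matrix gives a POVM $(P_a)_a$ with $\|P_a-F_a\|_2\le4tD$.

Do this for every question of both players. Fix $x,y$, let $D^2=\Def(F^x)$ and $D'^2=\Def(G^y)$, and put $\Delta=D^2+D'^2$. Since $\|G^y_b\|_2\le1+4tD'$, \eqref{eq:norms} gives
\[
\big|\psi(P^x_a\otimes Q^y_b)-\psi(F^x_a\otimes G^y_b)\big|\le4tD(1+4tD')+4tD'\le8t\sqrt\Delta+8t^2\Delta .
\]
The sum over $a$ and $b$ is at most
\[
8t^3\sqrt\Delta+8t^4\Delta\le\eps+\frac{16t^6}{\eps}\Delta+8t^4\Delta\le\eps+K\Delta .
\]
Averaging over $(x,y)$ shows that $(P,Q)$ wins with probability at least $\score(F,G)-\eps$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:hash}]
Expand both products. A term is indexed by sets $S_1,\dots,S_\ell$ and tuples of letters $g^1,\dots,g^\ell$. It has the coefficient $\prod_j\wh{F_j}(S_j,g^j)$, multiplied by a number $w$ in
$\psi(F_1\cdots F_\ell)$ and by a random number $w^\sharp$ in $\psi(F_1^\sharp\cdots F_\ell^\sharp)$. The number $w$ is the product, over the copies, of the value of $\psi$ on the ordered product of the letters placed on that copy.
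The number $w^\sharp$ is zero if $h$ is not injective on some $S_j\setminus H$. Otherwise it is the corresponding product after hashing, multiplied by the signs. In particular $|w|,|w^\sharp|\le\kappa^{dL}$.
The \emph{multiplicity} of $i$ is the number of sets $S_j$ that contain it. There are three kinds of terms.
\begin{itemize}
\item[(i)] Some index $i$ has multiplicity $1$. Then $w=0$, because letters have mean zero. If $i$ is heavy then $w^\sharp=0$ for the same reason. If $i$ is light then $\E w^\sharp=0$, because $\xi_i$ appears exactly once.
\item[(ii)] No index has multiplicity $1$, and every light index that occurs has multiplicity $2$. Then the signs cancel, and $w^\sharp=w$ whenever $h$ is injective on the light indices that occur.
So $|\E w^\sharp-w|\le2\kappa^{dL}(dL)^2/m$.
\item[(iii)] No index has multiplicity $1$, and some light index has multiplicity at least $3$. Here we use $|\E w^\sharp-w|\le2\kappa^{dL}$.
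\end{itemize}
Put $f_j(S)=\sum_g|\wh{F_j}(S,g)|$. By Cauchy--Schwarz, $\sum_Sf_j(S)^2\le r^d$, and $\sum_{S\ni i}f_j(S)^2\le r^d\tau$ for light $i$. It suffices to show that the sum of $\prod_jf_j(S_j)$ is at most
$(d+1)^L(dLr)^{dL}$ over the tuples of kind (ii), and at most $\sqrt\tau$ times this over the tuples of kind (iii).

List each $S_j$ in increasing order. The \emph{pattern} of a tuple records the sizes of the sets, which positions in these lists hold equal indices, and, for kind (iii), one class of at least three equal positions holding a light index.
A pattern with $b\le dL$ positions can be encoded by labelling each position with an element of $[dL]$, giving the distinguished class the label $1$. So for each kind there are at most $(d+1)^L(dL)^{dL}$ patterns.

Fix a pattern, and regard $f_j$ as a function of $|S_j|$ indices that vanishes unless they are increasing. The sum for this pattern is at most the sum of $\prod_jf_j$ over one free variable for each class, where the distinguished variable, if there is one, runs over light indices only.
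Every variable occurs in at least two factors. For nonnegative sequences $a_1,\dots,a_p$ with $p\ge2$ we have
\[
\sum_ia_1(i)\cdots a_p(i)\le\prod_{l=1}^p\Big(\sum_ia_l(i)^2\Big)^{1/2}.
\]
We apply this to one variable after another, as in Finner's inequality~\cite{Finner}. Each application replaces the factors containing that variable by their $\ell_2$ norms in it. At the end we are left with
$\prod_j(\sum_Sf_j(S)^2)^{1/2}\le r^{dL}$, which settles kind (ii).

For kind (iii), leave the distinguished variable $i$ until last. At that point at least three factors depend on $i$, and the one coming from $f_j$ is at most
$(\sum_{S\ni i}f_j(S)^2)^{1/2}\le r^{d/2}\sqrt\tau$. Bound one of them in this way and apply the displayed inequality to the others. This gives $r^{dL}\sqrt\tau$ and completes the proof.
\end{proof}

\end{document}
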